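\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\epsilon}
\newcommand{\outline}{\smallskip\noindent{\bf Outline of the strategy.} }

\title[A two-term Weyl law on curved domains with edges]{A two-term Weyl law for the Steklov and sloshing problems on curved domains with edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

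\begin{document}

\begin{abstract}
We find the second term in Weyl's law for the Steklov problem on Riemannian domains of dimension $d\ge3$ whose boundary consists of smooth faces meeting along smooth edges. The faces and edges may be curved, the dihedral angle may vary anywhere in $(0,2\pi)$, and part of the boundary may carry the Neumann condition, as in the sloshing problem. The only dynamical hypothesis is that closed branching geodesics have measure zero, and we show that it holds generically.

The second coefficient is the sum of a mean curvature term and an integral over the edges of a relative trace on a planar sector. We evaluate this trace in closed form when $d=3$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega$ be a connected, relatively compact Lipschitz domain in a smooth $d$-dimensional Riemannian manifold with metric $g$, and let $\Gamma\subset\partial\Omega$. We consider the eigenvalue problem
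\begin{equation}\label{e:problem}
\Delta u=0\text{ in }\Omega,\qquad \partial_\nu u=\sigma u\text{ on }\Gamma,\qquad \partial_\nu u=0\text{ on }\partial\Omega\setminus\Gamma .
\end{equation}
For $\Gamma=\partial\Omega$ this is the Steklov problem. Otherwise it is the sloshing problem with free surface $\Gamma$. We write $N(\sigma)$ for the number of eigenvalues less than $\sigma$, counted with multiplicity.

In the plane, the effect of a corner on the large eigenvalues is well understood \cite{LPPS,GMW}. Galkowski, Malagutti and Wang \cite{GMW} describe it through the scattering matrix of the Dirichlet-to-Neumann map of $-\Delta+M^2$ on a sector, for bounded $M$. They propose this as a route to piecewise smooth domains in higher dimensions. There a corner becomes an edge, and $M$ is the momentum along the edge, so it is as large as $\sigma$. Moreover, the surface waves now follow trajectories which split each time they meet an edge. In this paper we determine the effect of curved edges on $N(\sigma)$. Throughout,
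\[
d\ge3,\qquad n=d-1,\qquad m=d-2,
\]
and $\omega_j$ is the volume of the unit ball in $\R^j$.

\begin{definition}[Domains with edges]
We call $(\Omega,\Gamma)$ a \emph{domain with edges} if the following hold.
\begin{enumerate}
\item $\Gamma$ is a finite union of compact smooth hypersurfaces with smooth, possibly empty, boundary, called \emph{faces}. Their interiors are disjoint and open in $\partial\Omega$.
\item The union $E$ of the boundaries of the faces is a closed smooth submanifold of codimension two. Near each $y\in E$, the set $\partial\Omega$ consists of two smooth hypersurfaces with common boundary $E$, meeting at an interior angle $\alpha(y)\in(0,2\pi)$.
\end{enumerate}
Let $k(y)\in\{1,2\}$ be the number of these two hypersurfaces which lie in $\Gamma$. Let $\II$ be the shape operator of the faces, positive for a ball, and put $H=\tr\II$.
\end{definition}

\begin{definition}[Branching geodesics]
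A \emph{branching geodesic} is a unit speed curve in $\Gamma$ which is a geodesic inside each face and meets $E$ transversally. At $E$ it continues into any adjacent face, possibly the one it came from, keeping the component of its velocity tangent to $E$. We call $(\Omega,\Gamma)$ \emph{non-periodic} if the unit tangent vectors of closed branching geodesics form a set of measure zero.
\end{definition}

\begin{definition}[The edge coefficient]
Consider the planar sector of angle $\alpha$ and choose $k$ of its two sides. Given $f\in L^2(\R_+)^k$, let $u\in H^1$ solve $(-\Delta+1)u=0$, with $\partial_\nu u=f$ on the chosen sides and $\partial_\nu u=0$ on the remaining side, if any. Let $G_{\alpha,k}f$ be the trace of $u$ on the chosen sides. The difference $G_{\alpha,k}-G_{k\pi/2,k}$ is trace class (Lemma~\ref{l:KL}), and we set
\[
c_k(\alpha)=\frac{\omega_m}{(2\pi)^m}\Big(\tr\big(G_{\alpha,k}^m-G_{k\pi/2,k}^m\big)+\frac{2-k}{4}\Big).
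\]
\end{definition}

\begin{theorem}\label{t:main}
Let $(\Omega,\Gamma)$ be a non-periodic domain with edges. Then, as $\sigma\to\infty$,
\begin{equation}\label{e:main}
N(\sigma)=\frac{\omega_n|\Gamma|}{(2\pi)^n}\,\sigma^n+\Big(\frac{m\,\omega_n}{2(2\pi)^n}\int_\Gamma H+\int_E c_{k(y)}(\alpha(y))\,dy\Big)\sigma^{n-1}+o(\sigma^{n-1}).
\end{equation}
If $d=3$, then
\begin{equation}\label{e:c3}
c_k(\alpha)=\frac{k}{2\pi}\int_0^\infty\Big(\frac{\tanh\pi s}{\tanh\alpha s}-1\Big)\,ds .
\end{equation}
\end{theorem}

If we write \eqref{e:main} as $N(\sigma)=A_0\sigma^n+A_1\sigma^{n-1}+o(\sigma^{n-1})$, the $j$th eigenvalue is $(j/A_0)^{1/n}-A_1/(nA_0)+o(1)$. Some dynamical hypothesis is needed. For instance, a half-ball with the Neumann condition on its flat face has integer eigenvalues, with multiplicities of order $\sigma^{n-1}$. This behaviour is exceptional.

\begin{proposition}\label{p:generic}
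A given domain with edges is non-periodic for a residual set of smooth metrics $g$. If $\Omega\subset\R^d$ and $\II$ is definite on each face, it is also non-periodic for a residual set of small normal displacements of the faces which vanish to infinite order on $E$.
\end{proposition}

For a container with a flat free surface there is no branching, and the hypothesis concerns only the ordinary billiard in $\Gamma$.

\begin{corollary}[Sloshing]
Let $\Omega\subset\R^3$ be a container with flat free surface $\Gamma$, whose walls are smooth near $\partial\Gamma$ and meet $\Gamma$ at the angle $\alpha(y)$. If the periodic billiard trajectories in $\Gamma$ have measure zero, then
\[
N(\sigma)=\frac{|\Gamma|}{4\pi}\sigma^2+\frac{\sigma}{2\pi}\int_{\partial\Gamma}\int_0^\infty\Big(\frac{\tanh\pi s}{\tanh\alpha(y)s}-1\Big)ds\,dy+o(\sigma).
\]
\end{corollary}

The hypothesis of the corollary holds when $\Gamma$ is strictly convex and analytic \cite[\S1.3]{SV}, and for generic smooth $\Gamma$ \cite{PeSt}.

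\begin{remark}
For $d=3$, the function $c_2$ is strictly convex, with $c_2(\pi)=0$ and $c_2'(\pi)=-1/8\pi$. When an edge is rounded off, the curvature term in \eqref{e:main} contributes $(\pi-\alpha)/8\pi$ per unit length in the limit. Thus a true edge always contributes strictly more than its curvature.
\end{remark}

\paragraph{\bf Previous work on the second term} \

When $\partial\Omega$ is smooth, the Dirichlet-to-Neumann map is pseudodifferential and \eqref{e:main} follows from the theorem of Duistermaat and Guillemin \cite{DG}; see \cite{PS}. Girouard, Lagac\'e, Polterovich and Savo \cite{GLPS} proved a two-term law for cuboids by separating variables. They asked for an analogue on Riemannian manifolds with edges, under a non-periodicity assumption. Theorem~\ref{t:main} provides it.

Mayrand, Sen\'ecal and St-Amant \cite{MSS} found the second term for sloshing in a right isosceles prism, and conjectured it for some other prisms. The values
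\[
c_2(\tfrac\pi2)=\tfrac1{2\pi},\qquad c_1(\tfrac\pi2)=\tfrac1{4\pi},\qquad c_1(\tfrac\pi4)=\tfrac{1+2\sqrt2}{4\pi}
\]
given by \eqref{e:c3} agree with \cite{GLPS,MSS}. Park \cite{Pa} studies the regular tetrahedron. For $d=3$ and $\alpha<\pi$, he already uses the operators $G_{\alpha,2}$ to describe the edge coefficient. All these domains are flat and have vertices, and we do not treat vertices here.

The closest earlier work is that of Ivrii \cite{Iv18}. For the Steklov problem on domains with edges he obtains the remainder $O(\sigma^{n-1})$, and a two-term law when every angle exceeds $\pi$. His propagation argument uses a positive commutator estimate which fails for $\alpha<\pi$, where the sector carries edge waves \cite{Ur}. It therefore excludes every convex domain with an edge. He also points out that branching trajectories with infinitely many reflections in finite time may have positive measure. The general theory of branching billiards \cite{Sa} excludes this by hypothesis. Theorem~\ref{t:main} covers all angles and needs no such hypothesis.

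\subsection{Sketch of the strategy and outline of the paper}

We never construct the wave group of the Dirichlet-to-Neumann map. Instead we compare indices of quadratic forms.

\smallskip\noindent{\bf Counting on the faces.}
Part 1 concerns the Laplacian on the faces, with a general semiclassical transmission condition on the edges. Section~\ref{s:dirichlet} treats the Dirichlet condition. In Section~\ref{s:transmission} we show that the transmission condition adds a local term. As in Friedlander \cite{Fr} and in Bogomolny's transfer operator method \cite{Bo}, this term is the index of an operator on the edges. We average its spectral measure over the energy with a Poisson kernel. The average is determined by moments at a complex energy, and each moment involves only finitely many branchings. The limit is a mixture of Cauchy laws, as in Lloyd's model of disorder \cite{Ll}.

\smallskip\noindent{\bf The Steklov problem.}
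In Section~\ref{s:reduction} we project onto the surface wave at distances greater than $L/\sigma$ from the edges. Such projections are familiar for the Robin Laplacian \cite{PP,Kh}. The projection leaves an error near the edges, which we remove by a change of variables. What remains near an edge is a family of problems on a planar sector. Section~\ref{s:sector} identifies their contribution with a spectral shift, in the spirit of Vassiliev's formula for the second Weyl coefficient \cite[\S1.6]{SV}. Theorem~\ref{t:main} is proved in Section~\ref{s:proof}, and Proposition~\ref{p:generic} in Section~\ref{s:generic}. The appendix proves \eqref{e:c3}.

\smallskip\noindent{\bf Conventions.}
Put $h=1/\sigma$. Distances, gradients and function space norms are taken in the rescaled metric $h^{-2}g$. Curvatures, volumes $|\cdot|$, lengths of geodesics and phase space integrals refer to $g$. We write $\xi$ and $\eta$ for the semiclassical momenta on the faces and on the edges, and
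\[
\varkappa=\sqrt{(1-|\eta|^2)_+}\,.
\]
The index $\ind q$ of a Hermitian form is the largest dimension of a subspace on which it is negative definite. Thus
\[
N(\sigma)=\ind Q,\qquad Q(u)=\int_\Omega|\nabla u|^2-\int_\Gamma|u|^2,\quad u\in H^1(\Omega).
\]
We often use that $\ind q_1\le\ind q_2$ if $q_2(Tu)\le q_1(u)$ for some linear map $T$. Until Section~\ref{s:generic}, $(\Omega,\Gamma)$ is non-periodic.

\part{Counting on the faces}

\section{The Dirichlet condition}\label{s:dirichlet}

Let $Y$ be the disjoint union of the faces and let $\Sigma=\partial Y$, so that $\Sigma$ covers $E$ with $k$ sheets. A \emph{face form} is a form on $H^1(Y)$ of the type
\[
a(f)=\int_Y|\nabla f|^2-|f|^2+h\langle S\nabla f,\nabla f\rangle+hU|f|^2 .
\]
Here $S$ is a smooth field of symmetric endomorphisms and $U$ is a smooth real function, both independent of $h$. The corresponding differential operator is $P=P_0+hW$, where $P_0=-h^2\Delta_g-1$ and $W$ has principal symbol $p_1=\langle S\xi,\xi\rangle+U$. Let $N_D(a)$ be the index of $a$ on $H_0^1(Y)$.

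\outline We start from Ivrii's theorem for the Laplacian and switch on $W$ gradually. The derivative of the count is a trace over a spectral window of width $h$, and only its leading term is needed.

\begin{lemma}[The Dirichlet count]\label{l:dirichlet}
For every face form,
\[
N_D(a)=(2\pi h)^{-n}\vol\{|\xi|^2+hp_1<1\}-\tfrac14\omega_m|\Sigma|(2\pi h)^{-m}+o(h^{-m}).
\]
\end{lemma}

\begin{proof}
Billiard trajectories in $Y$ are branching geodesics, so the periodic ones have measure zero. Under this condition, Ivrii's theorem \cite{Iv80}, \cite[\S29.3]{Ho} states that the lemma holds when $S=0$ and $U$ is constant. For $0\le s\le1$ let $A_s=h^{-1}P_0+sW$, with Dirichlet conditions, and put $\langle c\rangle=(2\pi)^{-n}\int c\,\delta(|\xi|^2-1)\,dx\,d\xi$.

1. We claim that for $c\in C_c^\infty(T^*Y^\circ)$ and $\varphi$ Schwartz,
\begin{equation}\label{e:local}
h^m\tr\big(\Op(c)\varphi(A_s)\big)\to\langle c\rangle\int\varphi .
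\end{equation}
We may assume that $\frac12<|\xi|<2$ on $\supp c$. If $\hat\varphi$ is supported in a small neighbourhood of $0$, depending only on the distance from $\supp c$ to $\Sigma$, then \eqref{e:local} is the local trace formula \cite{DS}. Applied with $\varphi\ge0$, that formula also shows that the projectors $\Pi_j=1_{[j,j+1]}(A_s)$ satisfy
\begin{equation}\label{e:window}
\sup_jh^m\|\Op(c)\Pi_j\|_{HS}^2\le C,\qquad \limsup_{h\to0}h^m\|\Op(c)\Pi_j\|_{HS}^2\le C\langle|c|^2\rangle .
\end{equation}
So it suffices to prove \eqref{e:local} for $\hat\varphi\in C_c^\infty(\R\setminus0)$.

Consider the points of $\supp c\cap S^*Y$ whose billiard trajectory either returns at a time in $\supp\hat\varphi$, or fails to be transversal with finitely many reflections up to these times. They form a compact null set. By \eqref{e:window} and the Cauchy--Schwarz inequality, the part of $c$ in a small neighbourhood of this set contributes arbitrarily little. The rest of $c$ is a finite sum of symbols which are supported off $S^*Y$, or whose supports do not return to themselves at these times. They contribute $O(h^\infty)$, because wavefront sets propagate along transversally reflected rays \cite[Appendix A]{DZ}.

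2. Let $\varphi\in C_c^\infty$, and let $0\le\chi\le1$ be a cutoff to a collar of $\Sigma$ of $g$-width $\delta$. Ivrii's theorem gives $h^m\tr\varphi(A_0)\to\langle1\rangle\int\varphi$. Subtracting \eqref{e:local}, we obtain for $K\ge1$
\[
\limsup h^m\|\chi 1_{[-K,K]}(A_0)\|_{HS}^2\le CK\delta .
\]
The operator $T=(A_0-i)\varphi(A_s)$ is uniformly bounded, by elliptic regularity, and has rank $O(h^{-m})$, by the min-max principle. Write $\varphi(A_s)=(A_0-i)^{-1}T$ and split the spectrum of $A_0$ at $\pm K$. This gives
\[
\limsup h^m\|\chi\varphi(A_s)\|_{HS}^2\le C(K\delta+K^{-2}),
\]
which is small when $\delta$ is small and $K$ is chosen suitably. Caccioppoli's inequality gives the same bound for $\chi\nabla\varphi(A_s)$. Together with Step 1,
\[
h^m\tr(W\varphi(A_s))\to\langle p_1\rangle\int\varphi,
\]
and the left side is bounded uniformly in $s$.

3. Let $F$ be a smooth function which equals $1$ near $-\infty$ and $0$ near $+\infty$. Then
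\[
\tr F(A_1)-\tr F(A_0)=\int_0^1\tr(WF'(A_s))\,ds=-(\langle p_1\rangle+o(1))h^{-m}.
\]
Approximate $1_{(-\infty,0)}$ from above and below by such functions, and apply Ivrii's theorem to $\tr F(A_0)$. The lemma follows, since $-\langle p_1\rangle h^{-m}$ is the change in the volume term.
\end{proof}

\section{Transmission conditions}\label{s:transmission}

We now count the negative directions of $a(f)+\langle Bf,f\rangle_\Sigma$, where $B$ acts on the traces of $f$.

\outline We first describe the Dirichlet-to-Neumann map of the faces at a complex energy. Non-periodicity then makes its moments local. Harmonic averaging and monotonicity take us back to real energies.

\smallskip
A bounded family $f=f_h\in L^2(\Sigma)$ is \emph{concentrated at} $\rho\in T^*\Sigma$ if $\|f-\Op(c)f\|_{H^1}\to0$ for each $c\in C_c^\infty(T^*\Sigma)$ equal to $1$ near $\rho$. It is concentrated at $\rho\in T^*E$ if it is a sum of families concentrated at the $k$ lifts of $\rho$. We then regard it as $\mathbb C^k$-valued.

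Let $B=B_h$ be uniformly bounded self-adjoint operators on $L^2(\Sigma)$. Let $b$ be a bounded measurable function on $T^*E$ with values in the Hermitian $k\times k$ matrices. We say that $B$ has \emph{symbol} $b$ if, for almost every $\rho$, we have $\|(B-b(\rho))f\|\to0$ whenever $f$ is concentrated at $\rho$.

Subspaces $\mc V=\mc V_h\subset H^1(\Sigma)$, with $L^2$-orthogonal projectors $\Pi$, are \emph{admissible with radius $R$} if:
\begin{enumerate}
\item $\|f\|_{H^1}\le C\|f\|$ on $\mc V$;
\item $(2\pi h)^m\dim\mc V\to\omega_mR^m|\Sigma|$;
\item for almost every $\rho=(y,\eta)$ with $|\eta|<R$, we have $\|(1-\Pi)f\|_{H^1}\to0$ whenever $f$ is concentrated at $\rho$.
\end{enumerate}

Finally, let $q$ be a Hermitian form on a space equipped with a linear map $\ell$ to $\mathbb C^k$. Define
\begin{equation}\label{e:I}
\mc I(q,\eta)=\begin{dcases}\int_\R\ind\big(q+\varkappa t\,|\ell\cdot|^2\big)\frac{dt}{\pi(1+t^2)},&|\eta|<1,\\ \ind\big(q+\sqrt{|\eta|^2-1}\,|\ell\cdot|^2\big),&|\eta|>1.\end{dcases}
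\end{equation}
For a $k\times k$ matrix we take $\ell$ to be the identity.

\begin{proposition}[The transmission count]\label{p:transmission}
Let $a$ be a face form, let $B$ have symbol $b$, and let $R\ge2$. Assume that $b+\sqrt{|\eta|^2-1}$ is invertible almost everywhere on $\{|\eta|>1\}$, and put
\[
\Theta=(2\pi)^{-m}\int_{T^*E\cap\{|\eta|<R\}}\mc I(b(y,\eta),\eta)\,dy\,d\eta .
\]
\begin{enumerate}
\item[(i)] If $\mc V$ is admissible with radius $R$, the index of $a(f)+\langle Bf,f\rangle_\Sigma$ on $\{f\in H^1(Y):f|_\Sigma\in\mc V\}$ is $N_D(a)+\Theta h^{-m}+o(h^{-m})$.
\item[(ii)] If $b=0$ for $|\eta|>R$, its index on $H^1(Y)$ is at most $N_D(a)+\Theta h^{-m}+o(h^{-m})$.
\end{enumerate}
\end{proposition}

Let $u$ solve $(P-hz)u=0$ with $u|_\Sigma=f$, and let $\mc N(z)f$ be its conormal derivative. Then $\mc N$ is meromorphic in $z$ with real poles, and
\begin{equation}\label{e:green}
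\langle\mc N(z)f,f\rangle=a(u)-hz\|u\|^2 .
\end{equation}
Put $Z(\eta)=-i\varkappa$ for $|\eta|<1$, and $Z(\eta)=\sqrt{|\eta|^2-1}$ for $|\eta|>1$. Let $\beta$ be the billiard map of $Y$. It is defined almost everywhere on $\{|\eta|<1\}\subset T^*\Sigma$ and preserves measure.

\begin{lemma}[The map $\mc N$ at a complex energy]\label{l:N}
Fix $z$ with $\im z>0$. Then $\mc N(z):H^1(\Sigma)\to L^2(\Sigma)$ is bounded uniformly in $h$. Moreover, for almost every $\rho=(y,\eta)\in T^*\Sigma$, every $f$ concentrated at $\rho$ and every $\delta>0$,
\[
\mc N(z)f=Z(\eta)f+f_1+\dots+f_J+r .
\]
Here $f_j$ is concentrated at $\beta^j\rho$, $\limsup\|r\|\le\delta$, and $J=0$ if $|\eta|>1$.
\end{lemma}

\begin{proof}
1. The imaginary and real parts of \eqref{e:green} give $h\|u\|_{H^1}^2\le C\|\mc Nf\|\,\|f\|$. Apply Rellich's identity with a fixed vector field transversal to $\Sigma$. Its derivatives are $O(h)$ in the rescaled metric, so
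\[
\|\mc Nf\|^2\le C\|f\|_{H^1(\Sigma)}^2+Ch\|u\|_{H^1(Y)}^2 .
\]
The two estimates give the uniform bound.

2. The Dirichlet resolvent of $P-hz$ has norm $O(h^{-1})$. So $\mc N$ can be computed from solutions modulo $O(h^\infty)$. If $|\eta|>1$, the boundary layer solution gives $\mc Nf=Z(\eta)f+o(1)$.

If $|\eta|<1$, suppose that the geodesic from $\rho$ next meets $\Sigma$ transversally, after length $l$, at $\beta\rho=(y',\eta')$. Geometric optics along this segment \cite[\S24.2]{Ho} gives a solution with Dirichlet data $f+f'$ and conormal derivative $-i\varkappa f+i\varkappa'f'+o(1)$. Here $f'$ is concentrated at $\beta\rho$, and the transport equation gives
\[
\varkappa'\|f'\|^2=e^{-l\im z}\varkappa\|f\|^2+o(1).
\]
Therefore $\mc Nf=Z(\eta)f+i\varkappa'f'-\mc Nf'+o(1)$.

3. Iterate this identity $J$ times. By Step 1 the remainder is at most $C(\varkappa/\varkappa_J)^{1/2}e^{-l_J\im z/2}+o(1)$. Here $\varkappa_J$ is the value of $\varkappa$ at $\beta^J\rho$, and $l_J$ is the total length. By Poincar\'e recurrence, for almost every $\rho$ we have $l_J\to\infty$ and $\limsup_J\varkappa_J>0$.
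\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:transmission}]
Let $X(z)=\Pi(\mc N(z)+B)\Pi$, acting on $\mc V$. For fixed $z$ with $\im z>0$, it is uniformly bounded by Lemma~\ref{l:N}.

1. We claim that for each $p\ge0$,
\begin{equation}\label{e:moments}
(2\pi h)^m\tr X(z)^p\to\int_{|\eta|<R}\tr\,(b+Z)^p\,dy\,d\eta .
\end{equation}
The billiard map and the exchange of sheets preserve null sets. So for almost every $\rho\in T^*E$ with $|\eta|<R$, the conclusion of Lemma~\ref{l:N} and the defining properties of $b$ and $\mc V$ hold at $\rho$ and at all later points of all branching geodesics leaving $\rho$. By non-periodicity, for almost every $\rho$ none of these later points equals $\rho$.

Let $f$ be concentrated at such a $\rho$. By induction on $p$, the family $X^p\Pi f$ is the sum of $(b+Z)^pf$, finitely many families concentrated at later points, and an arbitrarily small remainder. Families concentrated at different points are asymptotically orthogonal, so
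\begin{equation}\label{e:diag}
\langle X^p\Pi f,f\rangle=\langle(b+Z)^pf,f\rangle+o(1).
\end{equation}

Now use windowed Fourier transforms in disjoint volume-preserving charts of $\Sigma$, with compactly supported windows of $g$-width $h^{1/2}$. They give unit vectors $e_\rho$, concentrated at $\rho$, such that
\[
T=(2\pi h)^{-m}\int_{\mc K}e_\rho\otimes e_\rho\,d\rho\le1
\]
for a compact set $\mc K\subset\{|\eta|<R\}\subset T^*\Sigma$ of nearly full measure. By admissibility, $h^m\tr\Pi(1-T)\Pi$ is as small as we like. Hence so is $h^m\tr(X^p\Pi(1-T))$. Dominated convergence and \eqref{e:diag} give the limit of $h^m\tr(X^p\Pi T)$, and \eqref{e:moments} follows.

2. Let $\im\zeta>0$. By \eqref{e:green}, $\im X(z)\le0$ for $\im z>0$. So $z\mapsto\tr(X(z)-\zeta)^{-1}$ is bounded and holomorphic in the upper half-plane, and it is the Poisson integral of its boundary values. Let $\mathsf P_z$ be the Poisson kernel and put
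\[
\mu_h=(2\pi h)^m\int_\R\ \sum_{\lambda\in\operatorname{spec}X(\tau)}\delta_\lambda\ \mathsf P_z(\tau)\,d\tau .
\]
The Stieltjes transform of $\mu_h$ is then $(2\pi h)^m\tr(X(z)-\zeta)^{-1}$. By \eqref{e:moments}, for large $|\zeta|$ it converges to
\[
\int_{|\eta|<R}\tr\,(b+Z-\zeta)^{-1}dy\,d\eta .
\]
For real $\lambda$, the function $(\lambda-i\varkappa-\zeta)^{-1}$ is the Stieltjes transform of the Cauchy law with centre $\lambda$ and width $\varkappa$. The total masses also converge. Hence $\mu_h$ converges weakly to a measure which has no atom at $0$ and gives $(-\infty,0)$ the mass $(2\pi)^m\Theta$. Thus
\[
h^m\int\ind X(\tau)\,\mathsf P_z(\tau)\,d\tau\to\Theta\qquad\text{whenever }\im z>0 .
\]
The functions $h^m\ind X(\tau)$ are uniformly bounded, and the Poisson kernels span a dense subspace of $L^1(\R)$. So $h^m\ind X(\tau)\to\Theta$ weak-$*$ in $L^\infty(\R)$.

3. Let $a_\tau=a-h\tau\|\cdot\|^2$, and let $M(\tau)$ be the index in (i) with $a_\tau$ in place of $a$. Away from the poles, decompose $f$ into an element of $H_0^1$ and a solution of $(P-h\tau)u=0$. This gives
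\[
M(\tau)=N_D(a_\tau)+\ind X(\tau).
\]
Since $M$ is nondecreasing, $M(0)$ lies between its averages over $[-\delta,0]$ and $[0,\delta]$. Step 2 and Lemma~\ref{l:dirichlet} prove (i) as $\delta\to0$.

4. For (ii), let $D=(-h^2\Delta_\Sigma)^{1/2}$ and $\Pi=1_{[0,R')}(D)$, with $R'>R$ large. Its range is admissible with radius $R'$. Given $f\in H^1(Y)$, put
\[
v=(1-\Pi)f|_\Sigma,\qquad f_2=\chi(hs)e^{-s\sqrt{D^2-1}}v,\qquad f_1=f-f_2 .
\]
Here $s$ is the distance to $\Sigma$ and $\chi$ is a cutoff near $0$. The coefficients of $a$ differ from those of the product form by $O(h(1+s))$. Hence, for all $F\in H^1(Y)$,
\[
\big|a(f_2,F)-\langle\sqrt{D^2-1}\,v,F\rangle_\Sigma\big|\le Ch\|D^{1/2}v\|\,\|F\|_{H^1}.
\]
Apply this with $F=f_1$, whose trace lies in the range of $\Pi$, and with $F=f_2$. For $\delta>0$ we get
\begin{multline*}
a(f)+\langle Bf,f\rangle_\Sigma\ge a(f_1)-Ch^2\|f_1\|_{H^1}^2+\langle(B-\delta)f_1,f_1\rangle_\Sigma\\+\big(\tfrac14R'-\|B\|-\delta^{-1}\|B\|^2\big)\|v\|^2 .
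\end{multline*}
For large $R'$ the last term is nonnegative. Now apply (i) to the face form $a-\delta h\|\cdot\|_{H^1}^2$ and the operator $B-\delta$. Its invertibility hypothesis holds for all but countably many $\delta$, and $\mc I(b-\delta,\eta)=0$ for $|\eta|>R$. Letting $\delta\to0$ proves (ii).
\end{proof}

\part{The Steklov problem on domains with edges}

\section{Reduction to the faces and the edges}\label{s:reduction}

This section bounds $Q$ from above and below by a face form coupled to a second form, whose negative directions lie near $E$.

\outline We project onto the profile $e^{-t}$ in collars of the faces. The collars become thin near $E$, and this creates an error in a layer of width $O(1)$. A change of variables converts that error into a boundary term.

\smallskip
Let $x$ be the distance to $\Sigma$ in $Y$, and let $t$ be the Fermi coordinate normal to the faces. Fix $\gamma,\delta_0>0$ small, depending only on $(\Omega,\Gamma)$. Fix $\chi\in C_c^\infty((-\frac34,\frac34);[0,1])$ equal to $1$ near $0$. For $L$ large set
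\[
Y_L=\{x>L\},\qquad T=\gamma\min(x,\delta_0/h),\qquad \mc C=\{x>L,\ 0<t<T\}\subset\Omega ,
\]
and let $\psi=c_Te^{-t}\chi(t/T)$, where $c_T>0$ is chosen so that $\int_0^T\psi^2dt=1$. We identify $\partial Y_L$ with $\Sigma$ along normal geodesics. For $u\in H^1(\Omega)$ put
\[
f=\int_0^Tu\psi\,dt\in H^1(Y_L),\qquad w=u-1_{\mc C}f\psi .
\]
Then $w$ lies in the space $\mc W$ defined by three conditions:
\begin{enumerate}
\item $w$ is of class $H^1$ off the interface $\{x=L,\ t<T\}$;
\item $\int_0^T w\psi\,dt=0$ for $x>L$;
\item $w|_{x=L-0}-w|_{x=L+0}=(\ell w)\psi$ on the interface, where $\ell w=\int_0^T w|_{x=L-0}\,\psi\,dt$.
\end{enumerate}
The map $u\mapsto(f,w)$ is a bijection onto the pairs with $f|_\Sigma=\ell w$. Gradients of $w$ are taken off the interface.

Let $a$ be the face form on $Y_L$ with $S=\II-\frac12H$ and $U=-\frac12H$. With $s=x-L$, put
\[
\mc E(f)=\int_{Y_L}(1+s)^{-4}(|\nabla f|^2+|f|^2).
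\]

\begin{lemma}[Projection onto the surface wave]\label{l:collar}
There are $c,C>0$ such that, for $L$ large and $h<h_0(L)$,
\[
|Q(u)-a(f)-Q(w)|\le Ce^{-cL}\big(\|\nabla w\|^2+\mc E(f)+h\|f\|_{H^1}^2\big).
\]
Moreover,
\begin{equation}\label{e:fibre}
\int_{Y_L}|w|^2\le\tfrac23\int_{\mc C}|\partial_tw|^2\qquad\text{fibre by fibre.}
\end{equation}
\end{lemma}

\begin{proof}
In Fermi coordinates,
\[
\int_{\mc C}|\nabla u|^2=\int_{Y_L}\int_0^T\big(J|\partial_tu|^2+\langle M\nabla_Yu,\nabla_Yu\rangle\big)\,dt,
\]
where $J=1-htH+O(h^2t^2)$ and $M=1+ht(2\II-H)+O(h^2t^2)$.

1. Up to errors $O(e^{-cT})$ we have $\psi=\sqrt2e^{-t}$, $\nabla_Y\psi=0$, $\int t\psi^2=\int t\psi'^2=\frac12$ and $\int\psi'^2=1$. Hence the part of $Q(f\psi)$ over $\mc C$ equals $a(f)$, up to an error at most $C\int(h^2+e^{-cT})(|\nabla f|^2+|f|^2)$.

2. Fix a fibre and put $\Psi(t)=\int_t^T\psi$. The condition $\int w\psi=0$ says that $w(0)\Psi(0)=-\int\Psi\,\partial_tw$. Therefore
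\[
|w(0)|^2\le(\tfrac12+Ce^{-cT})\|\partial_tw\|^2,\qquad \|w\|\le CT\|\partial_tw\|,
\]
with norms in $L^2(0,T)$. This gives \eqref{e:fibre}, since $J$ is close to $1$.

3. In the cross term between $f\psi$ and $w$, replacing $J$ and $M$ by $1$ costs at most $Ch(|f|+|\nabla f|)\|\nabla w\|$ on each fibre. Next, $\psi'(0)=-\psi(0)$ and $\psi''=\psi+O(e^{-cT})$. So orthogonality gives
\[
\int\psi'\partial_tw-\psi(0)w(0)=O(e^{-cT})\|w\|,\qquad \int\psi\nabla_Yw=-\int w\nabla_Y\psi=O(e^{-cT})\|w\| .
\]
By Step 2, the cross term is thus at most $C(h+e^{-cT})(|f|+|\nabla f|)\|\nabla w\|$ on each fibre. The lemma follows from the Cauchy--Schwarz inequality, because $e^{-cT}\le Ce^{-c'L}(1+s)^{-4}+O(h^\infty)$.
\end{proof}

\begin{lemma}[Removing the layer]\label{l:layer}
There are $c,C>0$ with the following property. For $\e>0$ small and $h<h_0(L,\e)$, there are isomorphisms $\Phi_\pm$ of $H^1(Y_L)$ such that
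\[
\pm\big(a(\Phi_\pm f)-a(f)\big)\ge c\e\,\mc E(f)-C\e\big(\|f\|_\Sigma^2+h\|f\|_{H^1}^2\big).
\]
They multiply the trace on $\Sigma$ by a constant $1+O(\e)$, and they change $\mc E$ and the $H^1$ norm by bounded factors.
\end{lemma}

\begin{proof}
1. Consider first the form $\int|\partial_sf|^2+|\nabla_yf|^2-|f|^2$ on the product $\Sigma\times\R_+$. Put
\[
\theta=(1+s)^{-2},\qquad \phi(s)=\int_0^s(1+2\e\theta),\qquad \mu=1+\e(\theta+\tfrac1{20}\theta^2),\qquad \Phi_+f=\mu\cdot(f\circ\phi).
\]
Integrating by parts and changing variables,
\begin{multline*}
a(\Phi_+f)=\int\Big(\mu^2\phi'|\partial_sf|^2+\frac{\mu^2}{\phi'}(|\nabla_yf|^2-|f|^2)-\frac{\mu\mu''}{\phi'}|f|^2\Big)d\phi\,dy\\-\mu(0)\mu'(0)\|f\|_\Sigma^2 .
\end{multline*}
We have $\mu''=\e(6\theta^2+\theta^3)$ and $\theta\circ\phi=(1+O(\e))\theta$. Hence $a(\Phi_+f)-a(f)$ equals
\[
\e\int(4\theta+\tfrac1{10}\theta^2)|\partial_sf|^2+\tfrac1{10}\theta^2|\nabla_yf|^2-(\tfrac{61}{10}\theta^2+\theta^3)|f|^2,
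\]
up to errors $O(\e)\|f\|_\Sigma^2$ and $O(\e^2)\int\theta|\partial_sf|^2+\theta^2(|\nabla_yf|^2+|f|^2)$. Expanding $\int\theta\,|\partial_sf-\frac32(1+s)^{-1}f|^2\ge0$ gives the Hardy inequality
\[
\int\theta|\partial_sf|^2\ge\tfrac94\int\theta^2|f|^2-\tfrac32\|f\|_\Sigma^2 .
\]
Since $\frac72\cdot\frac94>\frac{71}{10}$, the claim follows in the product case. For $\Phi_-$ replace $\e$ by $-\e$.

2. On $Y_L$ use boundary normal coordinates, and multiply $\phi-s$ and $\mu-1$ by a cutoff in $hs$. Both functions are $O(\e)$. The $s$-derivatives of the cutoff, of the volume density and of the coefficients of $a$ are $O(h)$. So the additional errors are $O(\e h+h^2)\|f\|_{H^1}^2$.
\end{proof}

\begin{proposition}[Two-sided reduction]\label{p:reduction}
Let $L$ be large, $L^{-5}\le\e\le L^{-4}$ and $h<h_0(L)$. On the pairs $(f,w)\in H^1(Y_L)\times\mc W$ with $f|_\Sigma=\ell w$, define
\begin{gather*}
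\mathfrak q^\pm(f,w)=a(f)\pm\e h\|f\|_{H^1}^2+Q^\pm(w),\\
Q^\pm(w)=(1\pm\e)\int|\nabla w|^2-(1\mp\e)\int_\Gamma|w|^2\pm\e\|\ell w\|^2 .
\end{gather*}
Then $\ind\mathfrak q^+\le N(\sigma)\le\ind\mathfrak q^-$.
\end{proposition}

\begin{proof}
Use Lemma~\ref{l:layer} with its parameter equal to a large multiple of $e^{-cL}$. In the lower bound for $Q$ from Lemma~\ref{l:collar}, replace $f$ by $\Phi_+f$. In the upper bound, replace $f$ by $\Phi_-f$. Multiply $w$ by the same constant as the trace of $f$, so that the constraint is preserved. The term $\mc E(f)$ is absorbed. All remaining errors have coefficients $O(e^{-cL})$, which are smaller than $\e$.
\end{proof}

\section{The planar sector}\label{s:sector}

This section computes the contribution of one fibre over an edge. All constants are uniform for $\alpha$ in the range of $\alpha(y)$, and we put $\e=L^{-4}$.

\outline We first show that the upper and lower bounds differ by $O(1/L)$. We then apply both to a large truncated sector, whose spectrum is related to the operators $G_{\alpha,k}$.

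\smallskip
Take the sector of angle $\alpha$ with $k$ chosen sides, whose union we again call $\Gamma$. Define $\mc W$ and $\ell:\mc W\to\mathbb C^k$ as above, with $T=\gamma x$. Put
\[
q_\eta^\pm(w)=(1\pm\e)\int(|\nabla w|^2+|\eta|^2|w|^2)-(1\mp\e)\int_\Gamma|w|^2\pm\e|\ell w|^2 .
\]
Let $D_K$ be the union of the triangles $\{x<K,\ t<\gamma x\}$ along the chosen sides and the circular sector of radius $K\sqrt{1+\gamma^2}$ in the remaining directions. Thus $D_K=KD_1$. For $L'>L$, the \emph{Neumann truncation} of $q_\eta^\pm$ is the same form for functions on $D_{L'}$. The \emph{Dirichlet truncation} is its restriction to functions vanishing outside $D_{L'}$.

\begin{lemma}[The fibre forms]\label{l:fibre}
Let $q_\eta$ be $q_\eta^\pm$ or one of its truncations.
\begin{enumerate}
\item[(i)] There are $R\ge2$ and $C$, independent of $L$ and $L'$, such that $q_\eta\ge0$ for $|\eta|\ge R$, and $\ind(q_\eta+t|\ell\cdot|^2)\le CL$ for all $\eta$ and $t$.
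\item[(ii)] For $|\eta|>0$ outside a finite set, $q_\eta$ is nondegenerate on $\ker\ell$. If $\nu(|\eta|)$ is its index there and the matrix $b(|\eta|)$ is the Schur complement, then
\[
q_\eta\cong q_\eta|_{\ker\ell}\oplus b,\qquad \mc I(q_\eta,\eta)=\nu+\mc I(b,\eta).
\]
Between the exceptional values, $b$ is continuous and nondecreasing.
\item[(iii)] As $L'\to\infty$, the functions $\nu$ and $b$ of either truncation converge to those of $q_\eta^\pm$, locally uniformly away from $0$ and the exceptional values.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $\delta>0$, and uniformly in $L$, we have the trace inequality
\begin{equation}\label{e:trace}
\int_\Gamma|w|^2+|\ell w|^2\le\delta\int|\nabla w|^2+C_\delta\int|w|^2 .
\end{equation}
It gives the first part of (i). By \eqref{e:fibre}, the part of $q_\eta$ outside $D_L$ is nonnegative. So the index is at most $k$ plus the number of Steklov eigenvalues of $D_1$ below $2L$, which is $O(L)$.

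For $\eta\ne0$, \eqref{e:fibre} shows that $q_\eta$ is a coercive form plus a compact one. The compact part involves only $\ell w$ and the trace on $\Gamma\cap\partial D_L$. Since $q_\eta$ is strictly increasing in $|\eta|$, its index on $\ker\ell$ drops at each degenerate value. This proves (ii).

As $L'\to\infty$, the coercive parts converge monotonically. For the Dirichlet truncation this holds because cutoffs which are constant on the fibres of $\mc C$ preserve $\mc W$. Their inverses, composed on both sides with the compact trace map, therefore converge in norm. These operators determine $\nu$ and $b$, which proves (iii).
\end{proof}

\begin{proposition}[The contribution of a fibre]\label{p:sector}
We have
\[
\int_{\R^m}\mc I(q_\eta^\pm,\eta)\,d\eta=\frac{k\omega_nL}{2\pi}+\frac{k\omega_m}4+(2\pi)^mc_k(\alpha)+O(L^{-1}).
\]
\end{proposition}

\begin{proof}
Write $\mc I^\pm=\mc I(q_\eta^\pm,\eta)$, so that $\mc I^+\le\mc I^-$. Let $q^0$ and $\mc I^0$ be the same objects with $\e=0$.

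1. We show that $\int(\mc I^--\mc I^+)\,d\eta\le C/L$. Regard all these quantities as functions of $\lambda=|\eta|^2$. By \eqref{e:trace},
\[
q_\lambda^-\ge(1-2\e)q^0_{\lambda-C\e},\qquad q_\lambda^+\le(1+2\e)q^0_{\lambda+C\e}.
\]
The function $t\mapsto\ind(q+t|\ell\cdot|^2)$ is nonincreasing, with total variation at most $k$. So multiplying $\varkappa$ by $r>0$ changes the integral in \eqref{e:I} by at most $k|\log r|$. For $\lambda>C\e$ and $|\lambda-1|>\sqrt\e$, it follows that
\[
\mc I^-(\lambda)\le\mc I^0(\lambda-C\e)+C\sqrt\e,\qquad \mc I^+(\lambda)\ge\mc I^0(\lambda+C\e)-C\sqrt\e .
\]
For $\lambda>1$ this uses only monotonicity. All these functions are bounded by $CL$ and vanish for $|\eta|\ge R$. The excluded $\eta$ have measure $O(\sqrt\e)$. Finally, translating the density $\lambda_+^{m/2-1}$ by $C\e$ changes it by $O(\sqrt\e)$ in $L^1(-1,R^2+1)$. The integral is therefore $O(L\sqrt\e)=O(1/L)$.

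2. Let $G_K$ be defined like $G_{\alpha,k}$, but on $D_K$, with zero Neumann data on the rest of $\partial D_K$. Its norm is bounded uniformly for $K\ge1$, and we may assume that it is less than $R$. Let $N_K(|\eta|)$ be the number of its eigenvalues greater than $|\eta|$. By scaling, $N_K$ is the index of
\[
\int_{D_{L'}}(|\nabla u|^2+|\eta|^2|u|^2)-\int_\Gamma|u|^2,\qquad L'=K/|\eta| .
\]
For $|\eta|<R$ and $K$ large, the proof of Proposition~\ref{p:reduction} applies to this form, with $h=0$ and with $|\eta|^2|f|^2$ in place of $|\nabla_yf|^2$. The faces are now $k$ intervals with a Neumann condition at the far end. In Lemma~\ref{l:layer} we use no cutoff. The intervals then have length $\Lambda=L'-L+O(\e)$, and a Robin term of size $O(\Lambda^{-3})$ appears at the far end. That term changes the index by at most $k$ and has no effect on the limit below, so we suppress it.

Eliminating the intervals, we find for almost every $|\eta|<1$ that $N_K$ lies between the two numbers
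\[
k\Big\lfloor\frac{\varkappa\Lambda}\pi+\frac12\Big\rfloor+\ind\big(q^\pm_{\eta,L'}-\varkappa\tan(\varkappa\Lambda)\,|\ell\cdot|^2\big).
\]
Here $q^\pm_{\eta,L'}$ are the Neumann truncations. For $|\eta|>1$ the first term is absent, and the coefficient of $|\ell\cdot|^2$ tends to $\sqrt{|\eta|^2-1}$ as $K\to\infty$.

In particular, $N_K-kK\varkappa/\pi|\eta|$ is bounded uniformly in $K$. As $K\to\infty$, the phase $\varkappa\Lambda$ becomes equidistributed modulo $\pi$ on each subinterval of $0<|\eta|<1$. The tangent of a uniformly distributed angle has the Cauchy law. By Lemma~\ref{l:fibre}(iii), any weak-$*$ limit $\Xi$ of $N_K-kK\varkappa/\pi|\eta|$ therefore satisfies
\begin{equation}\label{e:sandwich}
\mc I^+-C\e\le\Xi+\frac{kL\varkappa}\pi\le\mc I^-+C\e\qquad(|\eta|<R).
\end{equation}

3. We identify $\Xi$. Let $G_K^0$ and $N_K^0$ be the corresponding objects for the rectangle $[0,kK]\times[0,\gamma K]$, with its bottom side chosen. The eigenvalues of $(G_K^0)^{-1}$ are $\langle\xi\rangle\tanh(\gamma K\langle\xi\rangle)$, where $\xi\in\frac\pi{kK}\{0,1,2,\dots\}$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. Hence $N_K^0-kK\varkappa/\pi|\eta|$ is bounded and tends weakly to $\frac121_{|\eta|<1}$.

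The Neumann Green functions of $-\Delta+1$ on all these domains are bounded by $C(1+|\log r|)e^{-cr}$ at distance $r$. If two of the domains coincide in a ball of radius comparable to $K$, their Green functions differ by $O(e^{-cK})$ in the concentric ball of half the radius. So for $p\ge2$ the kernels of the $p$th powers are continuous, and on the diagonal they depend on the domain at distance $cK$ only up to $O(e^{-c'K})$.

Near the points of $\Gamma$ with $x\ge K/2$, the domain $D_K$ and the rectangle coincide. Near the other points they coincide with the sectors of angles $\alpha$ and $k\pi/2$, respectively. Therefore
\[
\int_0^\infty p\lambda^{p-1}(N_K-N_K^0)(\lambda)\,d\lambda=\tr G_K^p-\tr(G_K^0)^p\to\tr\big(G_{\alpha,k}^p-G_{k\pi/2,k}^p\big).
\]
By Krein's trace formula \cite[Chapter 8]{Ya}, the limit equals $\int p\lambda^{p-1}\xi_\alpha(\lambda)\,d\lambda$. Here $\xi_\alpha\in L^1$ is the spectral shift function of the pair; it has compact support, and this formula holds for all $p\ge1$. The moments with $p\ge2$ determine $\xi_\alpha$, so $\Xi=\xi_\alpha(|\eta|)+\frac121_{|\eta|<1}$. Krein's formula with $p=m$ now gives
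\[
\int_{\R^m}\Xi\,d\eta=\omega_m\tr\big(G_{\alpha,k}^m-G_{k\pi/2,k}^m\big)+\frac{\omega_m}2=(2\pi)^mc_k(\alpha)+\frac{k\omega_m}4 .
\]
Since $\int\varkappa\,d\eta=\omega_n/2$, the proposition follows from \eqref{e:sandwich} and Step 1.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\outline We cut $E$ into small cells and freeze the angle on each. Separation of variables then turns the forms of Proposition~\ref{p:reduction} into those of Proposition~\ref{p:transmission}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $L$ large, let $\e=L^{-4}$, and apply Proposition~\ref{p:reduction} with $\e/2$.

1. Identify $Y$ with $Y_L$ by the map $x\mapsto x+L\chi_0(hx)$, where $\chi_0$ is a cutoff near $0$. The forms $a\pm\frac\e2h\|\cdot\|_{H^1}^2$ become face forms on $Y$, up to errors $O(h^2)\|\cdot\|^2_{H^1}$. Absorbing these errors by increasing $\e/2$ to $\e$, we obtain face forms $a^\pm$.

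The phase space volume in Lemma~\ref{l:dirichlet} is invariant under diffeomorphisms and under multiplication of the symbol by a positive function. So we may compute it on $Y_L$. There the region is given, to first order, by $|\xi|^2<1+h(H-\langle\II\xi,\xi\rangle/|\xi|^2)$. Thus
\begin{multline}\label{e:ND}
N_D(a^\pm)=\frac{\omega_n}{(2\pi h)^n}\Big(|\Gamma|-hL|\Sigma|+\frac{mh}2\int_\Gamma H\Big)\\-\frac{\omega_m|\Sigma|}{4(2\pi h)^m}+(O(\e)+o(1))h^{-m}.
\end{multline}

2. We choose coordinates near $E$. For $y\in E$, the tangent cone of $\Omega$ meets the normal plane to $E$ in a sector of angle $\alpha(y)$. Along each of its two sides, Fermi coordinates $(y,x,t)$ map the subsector $\{t\le2\gamma x\}$ into $\overline\Omega$. Both maps agree with the normal exponential map to first order at $E$. Interpolate between them with cutoffs in the polar angle. This gives a bi-Lipschitz parametrization of a neighbourhood of $E$ in $\overline\Omega$ by the bundle of sectors, which is given by Fermi coordinates on $\{t\le\gamma x\}$.

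Partition $E$ into finitely many small Lipschitz cells $E_i$, and pick $y_i\in E_i$. Over $E_i$, identify each sector with the one at $y_i$, rigidly on the two subsectors and linearly in the polar angle between them. For any $L'>L$, this represents a tube around $E_i$ as the product $E_i\times D_{L'}$, with metric distortion $1+O(\operatorname{diam}_gE_i+hL')$. In each fibre, the conditions defining $\mc W$ and the map $\ell$ are those of Section~\ref{s:sector}.

We take the cells so small that, for $h<h_0(L')$, the distortion is absorbed by replacing $\e/2$ with $\e$. We also arrange that $\sum_i|E_i|c_{k(y_i)}(\alpha(y_i))$ is within $1/L$ of $\int_Ec_k(\alpha)$. This is possible because $c_k$ is continuous, by Lemma~\ref{l:KL}.

3. We prove the upper bound. By \eqref{e:fibre}, the part of $Q^-$ outside the tubes is nonnegative, and we drop it. We also drop the continuity of $w$ between different cells. On $E_i$, expand $w$ in the Neumann eigenfunctions $\phi_j$, with $-h^2\Delta_E\phi_j=\eta_j^2\phi_j$. The resulting form is the direct sum of the Neumann truncations of $q^-_{\eta_j}$. The constraint says that $\ell w_j$ is the $j$th coefficient of $f|_\Sigma$.

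Let $\mc O$ be a finite union of short intervals around $0$ and the exceptional values in Lemma~\ref{l:fibre}(ii). There are three kinds of modes.
\begin{itemize}
\item If $\eta_j\ge R$, the form is nonnegative, and we drop it.
\item If $\eta_j\in\mc O$, it is nonnegative on a subspace of codimension at most $CL$. We drop it and add $CL$ to the index.
\item Otherwise it splits into a form of index $\nu(\eta_j)$ on $\ker\ell$ and the matrix $b(\eta_j)$ acting on $\ell w_j$.
\end{itemize}
Let $B$ act on the modes of the third kind by $b(\eta_j)$, and by $0$ on the others. Then
\[
N(\sigma)\le\ind\big(a^-+\langle B\cdot,\cdot\rangle_\Sigma\big)+\sum_{\text{third kind}}\nu(\eta_j)+CL\,\#\{\eta_j\in\mc O\},
\]
where all cells are included.

Suppose that $f$ is concentrated at $(y,\eta)$, with $y$ in the interior of a cell. Up to $o(1)$, it is supported in that cell and satisfies $(-h^2\Delta_E-|\eta|^2)f=0$. By the spectral theorem, $B$ therefore has symbol $b(|\eta|)$ for $|\eta|\in[0,R)\setminus\mc O$, and $0$ elsewhere. The invertibility hypothesis of Proposition~\ref{p:transmission} holds because $b$ is piecewise nondecreasing.

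Apply Proposition~\ref{p:transmission}(ii), and the one-term Weyl law on each cell. Then shrink $\mc O$ and let $L'\to\infty$, using Lemma~\ref{l:fibre} and dominated convergence. We obtain
\begin{equation}\label{e:upper}
\limsup_{h\to0}\,(2\pi h)^m\big(N(\sigma)-N_D(a^-)\big)\le\sum_i|E_i|\int\mc I(q^-_\eta,\eta)\,d\eta ,
\end{equation}
where the $i$th term uses the angle $\alpha(y_i)$.

4. For the lower bound, restrict $\mathfrak q^+$ to functions $w=\sum w_j\phi_j$. Here the $\phi_j$ are the Dirichlet eigenfunctions of the cells with $\eta_j<R$, and the $w_j$ vanish outside $D_{L'}$. The trace $f|_\Sigma$ then ranges over the span $\mc V$ of these eigenfunctions on each sheet. This space is admissible with radius $R$, by Weyl's law and the spectral theorem as in Step 3.

For $\eta_j\notin\mc O$, split the Dirichlet truncation of $q^+_{\eta_j}$ as before. For $\eta_j\in\mc O$, restrict $w_j$ to a fixed complement of $\ker\ell$. This gives a bounded matrix which is nondecreasing in $\eta_j$. Proposition~\ref{p:transmission}(i) and the same limits give
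\begin{equation}\label{e:lower}
\liminf_{h\to0}\,(2\pi h)^m\big(N(\sigma)-N_D(a^+)\big)\ge\sum_i|E_i|\int\mc I(q^+_\eta,\eta)\,d\eta .
\end{equation}

5. We have $|\Sigma|=\int_Ek$. By Proposition~\ref{p:sector}, the right sides of \eqref{e:upper} and \eqref{e:lower} both equal
\[
\frac{\omega_nL|\Sigma|}{2\pi}+\frac{\omega_m|\Sigma|}4+(2\pi)^m\int_Ec_k(\alpha)+O(L^{-1}).
\]
The first two terms cancel the terms containing $|\Sigma|$ in \eqref{e:ND}. Letting $L\to\infty$ proves \eqref{e:main}. Formula \eqref{e:c3} is proved in Lemma~\ref{l:KL}.
\end{proof}

\section{Non-periodic domains}\label{s:generic}

This section proves Proposition~\ref{p:generic} and gives an explicit example.

\outline We adapt the usual perturbation argument for bumpy metrics. A closed branching geodesic may run along the same segment several times, so we use perturbations of one sign.

\begin{proof}[Proof of Proposition~\ref{p:generic}]
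1. For large $p\in\mathbb N$, consider the closed branching geodesics of length at most $p$ whose distance to $E$ changes at speed at least $1/p$ whenever it is less than $1/p$. Every closed branching geodesic is of this kind for some $p$. These curves meet $E$ a bounded number of times. So the set $\mc Z_p$ of their tangent vectors is compact and depends upper semicontinuously on $g$. The condition $\vol\mc Z_p<1/q$ is therefore open for each $q\in\mathbb N$. By Baire's theorem, it suffices to make $\mc Z_p$ null by a small perturbation.

2. Each such geodesic $\mathsf c$ has a smooth local Poincar\'e map $\mc P$, defined by following the same sequence of faces. The fixed points at which $D\mc P\ne I$ form a null set.

Suppose that $D\mc P=I$ at $\mathsf c$. Choose a point of $\mathsf c$ in the interior of a face, at which $\mathsf c$ does not cross itself transversally. Take $V\ge0$ supported near this point, vanishing on $\mathsf c$, and with positive transversal Hessian at the point. The curve $\mathsf c$ persists for the metrics $(1+sV)g$. At $s=0$, the derivative $\partial_sD\mc P$ is the Hamiltonian matrix of a nonzero multiple of the form
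\[
J\mapsto\int_{\mathsf c}\operatorname{Hess}V(J,J)
\]
on normal Jacobi fields. This form is not zero, since every passage through $\supp V$ contributes with the same sign.

3. By compactness, finitely many such functions $V_i$ suffice. For the metrics $(1+\sum s_iV_i)g$ with $s$ small, every geodesic in $\mc Z_p$ is then a fixed point of one of finitely many maps $\mc P_s$. For each of them, the set of pairs $(s,\rho)$ with $D\mc P_s(\rho)=I$ is contained in a hypersurface. By Fubini's theorem, $\mc Z_p$ is null for almost every small $s$.

In the Euclidean case, the normal displacement $sV$ changes the metric of the face by $2sV\II+O(s^2)$. Since $\II$ is definite, the same argument applies.
\end{proof}

\begin{remark}[The cylinder]
Consider the Steklov problem on a circular cylinder of radius $r$ and height $l$ in $\R^3$. Along a branching geodesic, the velocity $\eta$ tangent to the edges is conserved. Take $\eta\in(0,1)$. Crossing a disc advances the polar angle by $2\arccos\eta$, and crossing the lateral face advances it by $l\eta/(r\sqrt{1-\eta^2})$. A nontrivial integer combination of these analytic functions is not constant, so it lies in $2\pi\mathbb Z$ for only countably many $\eta$. The cylinder is therefore non-periodic, and
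\[
N(\sigma)=\tfrac12r(r+l)\,\sigma^2+\big(\tfrac14l+2r\big)\sigma+o(\sigma).
\]
\end{remark}

\appendix

\section{The relative trace on a sector}

\begin{lemma}\label{l:KL}
The operator $G_{\alpha,k}-G_{k\pi/2,k}$ is trace class and depends continuously on $\alpha$ in the trace norm. If $d=3$, then \eqref{e:c3} holds.
\end{lemma}

\begin{proof}
Let $\mc A=-(r\partial_r)^2+r^2$, acting on $L^2(\R_+,dr/r)$. In polar coordinates $r^2(-\Delta+1)=\mc A-\partial_\theta^2$, and the normal derivative is $\pm r^{-1}\partial_\theta$. Hence $G_{\alpha,1}=\mc A^{-1/2}\coth(\alpha\mc A^{1/2})\,r$.

The Kontorovich--Lebedev transform \cite{Le} diagonalizes $\mc A$. It shows that the kernel of $G_{\alpha,1}$ with respect to $dr'$ is
\[
\frac2{\pi^2}\int_0^\infty\coth(\alpha s)\sinh(\pi s)K_{is}(r)K_{is}(r')\,ds,\qquad\text{and}\quad\int_0^\infty K_{is}(r)^2dr=\frac{\pi^2}{4\cosh\pi s}.
\]
Splitting into even and odd parts about the bisector, $G_{\alpha,2}$ is the direct sum of two such operators, with $\coth(\alpha s/2)$ and $\tanh(\alpha s/2)$ in place of $\coth(\alpha s)$.

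The differences are thus integrals of rank one operators, and they converge absolutely in the trace norm. This proves the first statement. Since $\coth(x/2)+\tanh(x/2)=2\coth x$, we also get
\begin{align*}
\tr(G_{\alpha,2}-G_{\pi,2})&=\int_0^\infty\tanh(\pi s)\big(\coth\alpha s-\coth\pi s\big)\,ds,\\
\tr(G_{\alpha,1}-G_{\pi/2,1})&=\frac12\int_0^\infty\tanh(\pi s)\big(\coth\alpha s-\coth\tfrac{\pi s}2\big)\,ds .
\end{align*}
Finally, $\tanh(\pi s)\coth(\pi s/2)=1+1/\cosh\pi s$ and $\int_0^\infty ds/\cosh\pi s=\frac12$. Together with $\omega_1/2\pi=1/\pi$, this gives \eqref{e:c3}.
\end{proof}

\end{document}
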